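\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{q}[thm]{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The index in the Margulis lemma]{Finite isometry groups and the index in the Margulis lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq 2$. If $\Gamma$ is a finitely generated virtually nilpotent group, for instance a finite group, write $F(\Gamma)$ for its largest normal nilpotent subgroup. The letters $C$ and $c$ stand for positive absolute constants. We prove the following two theorems.

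\begin{thm}\label{T-main}
There is $\varepsilon(n)>0$ with the following property. Suppose $\Ric\geq -(n-1)$, let $o\in M$, and let $\Gamma\subset \pi_1(M,o)$ be generated by the loops of length at most $\varepsilon(n)$. Then
\[
[\Gamma:F(\Gamma)]\leq \exp(Cn^4\log^2 n).
\]
\end{thm}

\begin{thm}\label{T-finite}
Let $G$ be a finite group of isometries of $M$.
\begin{itemize}
\item[(a)] If $\Ric\geq -(n-1)$ and $G$ has an orbit of diameter at most $c/n^2$, then $[G:F(G)]\leq \exp(Cn^4\log^2n)$.
\item[(b)] If $M$ is closed and $\Ric\geq 0$, then $[G:F(G)]\leq \exp(Cn^2\log^2 n)$. The same bound holds for the group of components of the isometry group of $M$.
\end{itemize}
\end{thm}

For a Sasaki-Einstein metric, He \cite{He} identified the identity component of the holomorphic isometry group, as conjectured by Martelli-Sparks-Yau \cite{MSY}, and he observed that the argument says nothing about finite groups outside that component. Theorem \ref{T-finite} restricts these finite groups for every closed Einstein manifold of positive scalar curvature. On Fano varieties, finite automorphism groups are controlled by Prokhorov-Shramov \cite{PS} through Birkar's boundedness theorem \cite{Bi}. We use no complex structure, and this is why the method reaches the Margulis lemma.

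That the group $\Gamma$ in Theorem \ref{T-main} is virtually nilpotent was conjectured by Gromov. Kapovitch-Wilking \cite{KW} proved it, with an index depending only on $n$, after the work of Fukaya-Yamaguchi \cite{FY} and Kapovitch-Petrunin-Tuschmann \cite{KPT} on sectional curvature; see also \cite{BGT, DSZZ}. These proofs go by contradiction and compactness, and they give no value for the index. Explicit values are classical under two-sided sectional curvature bounds \cite{BK}. We know of no published explicit value under a lower Ricci bound, even for closed manifolds with $\Ric>0$.

The bounds above are singly exponential, and no subexponential bound is possible. Products of Poincar\'e spheres give the index $60^{n/3}$ in Theorem \ref{T-main}, and the symmetric group $S_{n+2}$ acts on the round $n$-sphere. By scaling, Theorem \ref{T-main} applies to closed manifolds of almost nonnegative Ricci curvature, and to every finitely generated subgroup of $\pi_1(M)$ when $\Ric\geq 0$. We do not bound the nilpotency class, and $\varepsilon(n)$ is not explicit, because it depends on \cite{KW}. Theorem \ref{T-finite} is independent of \cite{KW}. Both theorems use the classification of finite simple groups.

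The main case is that of a finite group acting on an abelian normal subgroup $A$ through an abelian group $Q$. We show that few characters of $A$ vary slowly along a typical orbit, and that they continue to vary slowly on a definite proportion of $M$. Since $Q$ permutes characters, this bounds $|Q|$. The factors of $A$ may act at unrelated scales, and all these scales have to be treated at once.

\medskip

We first fix the setting. Let $m\geq n$ be an integer larger than an absolute constant $m_0$, and put $\kappa=m^{-3}$. In Propositions \ref{P-weight}--\ref{P-core}, $M$ denotes the quotient of a complete $n$-manifold with $\Ric\geq-\kappa$ by a normal subgroup of a finite isometry group. We let $G$ be the quotient group, and we assume that $\diam(Go)\leq 1$ for some $o\in M$. Calculus on $M$ is calculus with invariant functions on the manifold above it. For a subgroup $H\subset G$ put
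\[
\ell_H(x)=\diam(Hx)\leq 2d(o,x)+1.
\]
At least half of the elements $h\in H$ satisfy $d(x,hx)\geq \ell_H(x)/2$. Indeed, if $d(x,h_0x)=\ell_H(x)$, then one of $h$ and $hh_0$ does.

Let $\mu$ be the volume measure, $P_t=e^{t\Delta}$, and $p_t$ the heat kernel. The Li-Yau inequality \cite{LY} gives
\begin{equation}\label{E-LY}
|\nabla p_t|^2/p_t\leq 2\partial_tp_t+(2m/t+3m\kappa)p_t .
\end{equation}
For $0<t\leq 2m$ we have
\begin{gather}
\int \frac{|\nabla p_t(x,y)|^2}{p_t(x,y)}\,d\mu(y)\leq \frac{3m}t\qquad\text{(gradient in either variable)},\label{E-Fisher}\\
P_tf^2-(P_tf)^2\leq \frac{e^{2\kappa t}-1}{\kappa}P_t|\nabla f|^2\leq 4tP_t|\nabla f|^2,\label{E-Poinc}\\
\int p_t(x,\cdot)\log\frac{p_t(x,\cdot)}{p_t(x',\cdot)}\,d\mu\leq \frac{d(x,x')^2}{2t}.\label{E-Harnack}
\end{gather}
The first follows from \eqref{E-LY}; the others are the local Poincar\'e and log-Harnack inequalities \cite{BGL}. By \eqref{E-Harnack} and Pinsker's inequality,
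\begin{equation}\label{E-TV}
\|p_t(x,\cdot)-p_t(x',\cdot)\|_{L^1(\mu)}\leq d(x,x')/\sqrt t .
\end{equation}
For $t\leq1$, Laplacian comparison gives
\begin{equation}\label{E-tail}
\int_{d(x,y)\geq R}p_t(x,y)\,d\mu(y)\leq e^{m-R^2/16t}.
\end{equation}
Integrations by parts against $p_t$ are justified by cutoffs and the Gaussian bounds of \cite{LY}. All of this also holds on each $M/H$, and these quotients are $\mathrm{RCD}(-\kappa,m)$ spaces \cite{GKMS}.

Put $\beta_t(x,x')=\int\sqrt{p_t(x,\cdot)p_t(x',\cdot)}\,d\mu$. For $t\leq1$, the inequalities \eqref{E-Harnack} and \eqref{E-tail} give respectively
\begin{equation}\label{E-beta}
1-\beta_t(x,x')\leq \frac{d(x,x')^2}{4t},\qquad \beta_t(x,x')\leq\frac1{100}\ \text{ if }\ d(x,x')^2\geq 200mt.
\end{equation}
For $0<R\leq1$ let $\xi$ be the centered Gaussian field with covariance $\beta_t$, where $t=R^2/200m$, and put $\varphi_R=\sin\xi$. Then $\E\,\varphi_R(x)\varphi_R(x')=e^{-1}\sinh\beta_t(x,x')$. By \eqref{E-Fisher} and \eqref{E-beta},
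\begin{equation}\label{E-random}
\E|\nabla\varphi_R|^2\leq \frac{Cm^2}{R^2},\qquad \E|\varphi_R(x)-\varphi_R(x')|^2\geq c\ \text{ if }\ d(x,x')\geq R.
\end{equation}

We localize near $o$ by means of a weight.

\begin{prop}\label{P-weight}
There are a $G$-invariant probability measure $\nu=w\mu$, with $w$ positive and of class $C^3$, and a number $1\leq\Theta\leq Cm$ such that
\[
|\nabla\log w|\leq2,\qquad \Var_\nu f\leq\Theta\int|\nabla f|^2d\nu,\qquad\int d(o,\cdot)^2d\nu\leq m\Theta .
\]
If $M$ is a quotient of a closed manifold with $\Ric\geq0$ and diameter at most $1$, we can take $\Theta=1$.
\end{prop}

\begin{proof}
In the last case take $w$ constant and use the eigenvalue estimate of \cite{ZY}. In general let $\gamma(t)=t^me^{-t}/m!$ and $w_o=\int_0^\infty\gamma(t)p_t(o,\cdot)\,dt$. By Cauchy-Schwarz and \eqref{E-LY},
\[
\frac{|\nabla w_o|^2}{w_o}\leq\int_0^\infty\Big(-2\gamma'+\big(\tfrac{2m}t+3m\kappa\big)\gamma\Big)p_t\,dt=(2+3m\kappa)w_o .
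\]
Since $w_o(x)=w_x(o)$, each $w_{go}$ is within a factor $e^2$ of $w_o$. We let $w$ be the average of the $w_{go}$, and it suffices to prove the other two inequalities for $w_o\mu$. From $\Delta d^2\leq 3m+\kappa d^2$ we get $P_t(d(o,\cdot)^2)(o)\leq 3mte^{\kappa t}$, so the second moment is at most $Cm^2$.

Let $f$ be smooth and constant outside a compact set. Put $h(t)=P_tf(o)$ and $\tilde\gamma=m\gamma/t$, and take norms in $L^2(w_o\mu)$. We pair $f^2$ with $\Delta w_o=\int(\gamma-\tilde\gamma)p_t\,dt$. Using $\tilde\gamma\leq\gamma/2$ for $t\geq2m$, and \eqref{E-Poinc} for $t\leq 2m$, we get
\[
\tfrac12\|f\|^2\leq4\|f\|\|\nabla f\|+4m\|\nabla f\|^2+\int_0^{2m}h^2\tilde\gamma\,dt .
\]
Subtract a constant from $f$ so that $\int_0^{2m}h\tilde\gamma\,dt=0$. Under the Gamma density $\tilde\gamma$ conditioned on $t\leq2m$, the variable $\log t$ has a log-concave law of variance at most $C/m$. Its Poincar\'e constant is therefore at most $C/m$ \cite{Bo}. By \eqref{E-Fisher}, $h'^2\leq(3m/t)P_t|\nabla f|^2(o)$. Hence
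\[
\int_0^{2m}h^2\tilde\gamma\,dt\leq\frac Cm\int_0^{2m}t^2h'^2\tilde\gamma\,dt\leq Cm\|\nabla f\|^2 . \qedhere
\]
\end{proof}

From now on norms are taken with respect to $\nu$, and $\Delta_\nu=\Delta+\nabla\log w\cdot\nabla$. The bounds on $\ell_H$ and on the second moment, with the Poincar\'e inequality for $d(o,\cdot)^2$, give
\begin{equation}\label{E-moment}
\int\ell_H^2\,d\nu\leq Cm\Theta,\qquad\int\ell_H^4\,d\nu\leq Cm^4 .
\end{equation}
We need three consequences of $|\nabla\log w|\leq2$:
\begin{gather}
\|\Hess u\|_2\leq C(\|\Delta_\nu u\|_2+\|\nabla u\|_2),\label{E-Bochner}\\
\|P_tf-f\|_2^2\leq Ct\|\nabla f\|_2^2\quad(t\leq1),\qquad P_tw\leq Cw\quad(t\leq1/m).\label{E-smooth}
\end{gather}
For \eqref{E-Bochner}, integrate Bochner's formula against $w$ and integrate by parts once. The inequality extends from compactly supported functions to the domain of $\Delta_\nu$, because they form a core. The first part of \eqref{E-smooth} follows from $\frac d{dt}\|P_tf-f\|_2^2\leq\|\nabla f\|_2^2+4\|P_tf-f\|_2^2$, and the second follows from \eqref{E-tail}.

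Our first estimate says that a finite group acts at essentially one scale. The proof tests a divergence-free tensor against the solution of a Poisson equation, as in the almost-Schur lemma of De Lellis-Topping \cite{DT}.

\begin{prop}\label{P-scale}
There are absolute constants $C_0\geq1$ and $0<c_0\leq1$ such that every nontrivial subgroup $V\subset G$ has a scale $r\in(0,1]$ with
\[
\nu\{\ell_V\notin[r/\lambda,\lambda r]\}\leq m^{C_0}\lambda^{-c_0/\Theta}\qquad\text{for all }\lambda\geq1 .
\]
\end{prop}

\begin{proof}
Let $W$ be the space of real functions of mean zero on $V$, with the normalized $\ell^2$ norm. Define the Ginzburg-Landau energy
\[
e(\tau)=\min_f\int\Big(\tau|\nabla f|^2+(1-|f|^2)^2\Big)d\nu ,
\]
where $f:M\to W$ runs over equivariant maps. A minimizer with $|f|\leq1$ exists by truncation and local compactness. The function $e$ is concave, nondecreasing and at most $1$. Since $V$ acts freely almost everywhere, $e(0+)=0$. Equivariant maps have mean zero, so $e(\tau)=1$ for $\tau\geq2\Theta$. We claim that
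\begin{equation}\label{E-logistic}
\tau e'(\tau)\geq\frac c\Theta\,e(\tau)(1-e(\tau))\qquad\text{for almost every }\tau\leq1 .
\end{equation}

Let $f$ be a minimizer, and put
\[
\alpha=\tau|\nabla f|^2,\qquad v=1-|f|^2,\qquad\rho=\alpha+v^2,\qquad a=\int\alpha\,d\nu .
\]
Then $\tau e'=a$ wherever $e'$ exists. The Euler-Lagrange equation is $-\tau\Delta_\nu f=2vf$. It gives $a=2\int v(1-v)\,d\nu$ and $\tau^2\|\Delta_\nu f\|_2^2\leq2a$. Integrating by parts with cutoffs and using $|f|\leq 1$,
\[
\int|\nabla f|^4d\nu\leq\int|\nabla f|^2\big(|\Delta_\nu f|+2|\Hess f|\big)d\nu .
\]
With \eqref{E-Bochner} and $\tau\leq1$, this yields $\|\alpha\|_2^2\leq Ca$. Next multiply the equation by $\langle\nabla f,\nabla u\rangle$ and integrate. If $f_j$ are the components of $f$, we get
\[
\int\rho\,\Delta_\nu u\,d\nu=2\tau\int\sum_j\Hess u(\nabla f_j,\nabla f_j)\,d\nu ,
\]
first for compactly supported $u$ and then on the domain of $\Delta_\nu$. Choose $u$ with $\Delta_\nu u=\rho-e$. By \eqref{E-Bochner} and the Poincar\'e inequality, $\|\Hess u\|_2^2\leq C\Theta\Var_\nu\rho$. It follows that $\Var_\nu\rho\leq C\Theta a$. Finally $\rho-\rho^2\leq\alpha+v^2-v^4\leq\alpha+2v(1-v)$, so
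\[
e(1-e)=\Var_\nu\rho+\int(\rho-\rho^2)\,d\nu\leq C\Theta a .
\]
This proves \eqref{E-logistic}.

Let $r^2$ be the largest $\tau\leq1$ with $e(\tau)\leq1/2$. Integrating \eqref{E-logistic}, and using $e=1$ on $[2\Theta,\infty)$, we get for $\lambda\geq1$
\[
e(r^2/\lambda)\leq\lambda^{-c/\Theta},\qquad1-e(2\Theta\lambda r^2)\leq\lambda^{-c/\Theta}.
\]

It remains to compare $e$ with $\ell_V$. If $f$ is a minimizer for $\tau\leq1$, then $P_\tau f$ has mean zero on each orbit, so $|P_\tau f|\leq\ell_V/\sqrt\tau$ by \eqref{E-TV}. On the set $\{\ell_V\leq\sqrt\tau/4\}$ we thus have $|f|\leq1/2$ or $|f-P_\tau f|\geq1/4$. By \eqref{E-smooth} this set has measure at most $Ce(\tau)$, which gives the lower tail.

For the upper tail let $R\leq1$, and let $f(x)$ be the projection to $W$ of the function $h\mapsto\varphi_{R/2}(h^{-1}x)$. Then $|f|\leq1$, so $1-e(\tau)\geq\|f\|_2^2-\tau\|\nabla f\|_2^2$. By \eqref{E-random}, $\E|f(x)|^2\geq c$ whenever $\ell_V(x)\geq R$. Hence
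\[
c\,\nu\{\ell_V\geq R\}\leq1-e(\tau)+Cm^2\tau/R^2 .
\]
If $\lambda r\leq1$, take $R=\lambda r$ and $\tau=2\Theta\lambda r^2$. If $\sqrt\lambda\,r\leq1<\lambda r$, apply this case to $\sqrt\lambda$. Otherwise $\lambda r>\sqrt\lambda$, and \eqref{E-moment} applies.
\end{proof}

Next we show that groups acting at different scales use different parts of the dimension of $M$. For $H\subset G$ put
\[
p_t^H(x,y)=\frac1{|H|}\sum_{h\in H}p_t(hx,y),\qquad D_H(x,t)=\int p_t(x,\cdot)\log\frac{p_t(x,\cdot)}{p_t^H(x,\cdot)}\,d\mu\geq0,
\]
and $D_H(t)=\int D_H(x,t)\,d\nu(x)$.

\begin{prop}\label{P-entropy}
For $t\leq1$ we have
\begin{equation}\label{E-Dpoint}
D_H(x,t)\leq\ell_H(x)^2+4m\log\big(1+\ell_H(x)^2/t\big).
\end{equation}
Moreover there is a nonincreasing function $k:(0,1]\to[0,3m]$, independent of $H$, such that for $0<t\leq t'\leq1/e$
\begin{equation}\label{E-drop}
D_H(t)\leq\Big(1+\log\frac{t'}t\Big)\Big(k(t)-k(et')+D_H(t')+Cm\sqrt{t'}\Big).
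\end{equation}
\end{prop}

\begin{proof}
Let $S_H(x,t)=-\int p_t^H(x,\cdot)\log p_t^H(x,\cdot)\,d\mu$. Then $D_H=S_H-S_1$, where $1$ is the trivial group. The entropy $S_H$ increases with $t$, and $\partial_tS_1\leq3m/t$ by \eqref{E-Fisher}. By convexity and \eqref{E-Harnack}, $D_H(x,T)\leq\ell_H^2/2T$. So $D_H(x,t)\leq\ell_H^2/2T+3m\log(T/t)$ for $t\leq T\leq1$. The choice $T=\min(1,t+\ell_H^2)$ gives \eqref{E-Dpoint}.

Write $p=p_t^H(x,\cdot)$; this is the heat kernel of $M/H$. Let $\psi$ be the derivative of $\log p$ with respect to $x$ in a fixed direction. Then $\int\psi p\,d\mu=0$, and both $p$ and $\psi p$ solve the heat equation. By \eqref{E-Poinc} on $M/H$,
\[
\frac d{dt}\int\psi^2p\,d\mu=-2\int|\nabla\psi|^2p\,d\mu\leq-\frac{2\kappa}{e^{2\kappa t}-1}\int\psi^2p\,d\mu .
\]
Therefore
\[
k_H(t)=\frac{1-e^{-2\kappa t}}{2\kappa}\iint\frac{|\nabla_xp|^2}p\,d\mu\,d\nu(x)
\]
is nonincreasing, with values in $[0,3m]$. We have $(\partial_t-\Delta_x)S_H=\int|\nabla_xp|^2/p\,d\mu$. By \eqref{E-Fisher} and \eqref{E-Poinc}, the variance of $\log p$ under $p\mu$ is at most $12m$, so $|\nabla_xS_H|\leq6m/\sqrt t$. Integrating against $\nu$ gives
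\[
t\frac d{dt}\int S_H\,d\nu=k_H(t)+O(m\sqrt t).
\]
Put $k=k_1$, so that $-tD_H'=k-k_H+O(m\sqrt t)$. By monotonicity,
\begin{gather*}
D_H(t)-D_H(t')\leq\big(k(t)-k_H(t')\big)\log(t'/t)+Cm\sqrt{t'},\\
D_H(t')\geq D_H(t')-D_H(et')\geq k(et')-k_H(t')-Cm\sqrt{t'}.
\end{gather*}
Eliminating $k_H(t')$ gives \eqref{E-drop}.
\end{proof}

The third estimate carries small displacements from one part of $M$ to another. Flows that are Lipschitz on large sets are central in \cite{CN, KW}; here we need constants that are polynomial in $m$. Two facts used in the proof are known. The Hopf-Lax transform preserves upper Laplacian bounds (Mondino-Semola \cite{MS}), and its minimizing map has bounded compression (compare Gigli \cite{Gi}).

For a bounded Lipschitz function $U$ put
\[
\hat U(x)=\min_z\Big(U(z)+\tfrac12d(x,z)^2\Big).
\]
At almost every $x$ the function $\hat U$ is differentiable, and the unique minimizer is $\Phi_U(x)=\exp_x(-\nabla\hat U)$. Put $\eta=m^{-10}$.

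\begin{prop}\label{P-Lip}
Let $A\subset G$ be a subgroup. Let $U$ be bounded, $A$-invariant and $\eta$-Lipschitz, with $\Delta U\leq\eta$ in the sense of distributions, and put $\Phi=\Phi_U$. Then $\Phi_*\nu\leq2\nu$. For each $0<R\leq m^{-30}$ there is a set of $\nu$-measure at most $C\eta$ outside of which
\[
h\in A,\quad d(x,hx)\leq R\quad\Longrightarrow\quad d(\Phi x,h\Phi x)\leq m^{30}R .
\]
\end{prop}

\begin{proof}
Call a bounded function $V$ \emph{$\theta$-tame} if it is $\theta$-Lipschitz and $P_sV\leq V+\theta s$ for $s\leq1$. Thus $U$ is $\eta$-tame. For such a function, integration by parts gives $|\int(P_sV-V)\,d\nu|\leq C\theta s$. Together with the one-sided bound this implies
\begin{equation}\label{E-tame}
\|P_sV-V\|_1\leq C\theta s .
\end{equation}

Let $V$ be $\theta$-tame with $\theta\leq3\eta$, and let $z$ be a minimizer in the definition of $\hat V(x)$. Then $d(x,z)\leq2\theta$. The $W_2$ distance between $p_s(x,\cdot)\mu$ and $p_s(z,\cdot)\mu$ is at most $e^{\kappa s}d(x,z)$ \cite{AGS}. An optimal coupling gives
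\[
P_s\hat V(x)\leq P_sV(z)+\tfrac12e^{2\kappa s}d(x,z)^2\leq\hat V(x)+2\theta s ,
\]
so $\hat V$ is $2\theta$-tame. We also have
\begin{equation}\label{E-density}
(\Phi_V)_*\nu\leq e^{6\theta}\nu .
\end{equation}
To see this, let $\sigma_0$ be the normalized restriction of $\mu$ to a bounded set $E$ of positive measure. The measure $\sigma=(\Phi_V)_*\sigma_0$ minimizes $\sigma'\mapsto\frac12W_2(\sigma_0,\sigma')^2+\int V\,d\sigma'$. Compare it with $P_s\sigma$, using the evolution variational inequality \cite{AGS}
\[
\frac d{ds}\frac12W_2(\sigma_0,P_s\sigma)^2\leq\frac\kappa2W_2(\sigma_0,P_s\sigma)^2+\Ent_\mu\sigma_0-\Ent_\mu P_s\sigma .
\]
Letting $s\to0$ gives $\Ent_\mu\sigma\leq-\log\mu(E)+2\theta$. Hence $\mu(E)\leq e^{2\theta}\mu(E')$ whenever $\Phi_V(E)\subset E'$. Since $w\leq e^{4\theta}w\circ\Phi_V$, we obtain \eqref{E-density}.

Now let $|f|\leq1$ and $0<s\leq r\leq1$, and put $f_r=r^{-1}\int_0^rP_tf\,dt$. The function $f_r$ is $2r^{-1/2}$-Lipschitz by \eqref{E-TV}, and $|P_tf_r-f_r|\leq2t/r$. So $U'=U+\eta rf_r$ is $3\eta$-tame. Put
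\[
\psi=\frac{\widehat{U'}-\hat U}{\eta r}.
\]
Testing each minimum with the minimizer of the other gives
\[
f_r\circ\Phi_{U'}\leq \psi\leq f_r\circ\Phi .
\]
By \eqref{E-density}, the integrals of the two outer terms are both within $C\eta$ of $\int f_r\,d\nu$. Therefore $\|f_r\circ\Phi-\psi\|_1\leq C\eta$. By \eqref{E-tame}, $\|P_s\psi-\psi\|_1\leq Cs/r$. With \eqref{E-smooth} and \eqref{E-density} we obtain
\begin{equation}\label{E-approx}
\|f\circ\Phi-P_s\psi\|_1\leq C\big(\eta+\sqrt r\,\|\nabla f\|_2+s/r\big),
\end{equation}
and $P_s\psi$ is $s^{-1/2}$-Lipschitz because $|\psi|\leq1$.

Take $R'=m^{30}R/2$, $f=\varphi_{R'}$, $r=m^{-22}R'^2$ and $s=\eta r$. By \eqref{E-random}, the right side of \eqref{E-approx} has expectation at most $C\eta$. Independently of $f$, choose $x$ with law $\nu$, and then $x'$ with law $p_{R^2}(x,\cdot)\mu$. The law of $x'$ is at most $C\nu$ by \eqref{E-smooth}, and $\E\,d(x,x')\leq C\sqrt m\,R\leq\eta\sqrt s$. So $\E|f(\Phi x)-f(\Phi x')|\leq C\eta$. By \eqref{E-random}, the event $d(\Phi x,\Phi x')\geq R'$ has probability at most $C\eta$.

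Call $x$ good if this event has conditional probability less than $1/4$ given $x$. Since $\Phi$ is equivariant, the good set is $A$-invariant, and its complement has measure at most $C\eta$. Let $x$ be good and $d(x,hx)\leq R$. By \eqref{E-TV}, the densities $p_{R^2}(x,\cdot)$ and $p_{R^2}(hx,\cdot)$ have common mass at least $1/2$. So there is $x'$ such that $\Phi x'$ is within $R'$ of both $\Phi x$ and $\Phi(hx)=h\Phi x$.
\end{proof}

We can now treat the main case.

\begin{prop}\label{P-core}
Let $A$ be a product of abelian minimal normal subgroups of $G$, and suppose that $Q=G/C_G(A)$ is abelian. Then $\log|Q|\leq C\Theta m\log m$.
\end{prop}

\begin{proof}
After discarding factors, we may assume that $A=V_1\times\dots\times V_N$ with $V_i$ minimal normal, and that the groups $G_i=C_G(V_1\cdots V_i)$ decrease strictly from $G_0=G$. It suffices to treat $N\leq m^3$. Indeed, if $N$ were larger, the result for the first $m^3$ factors would give $2^{m^3}\leq\exp(Cm^2\log m)$, which fails for $m\geq m_0$.

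Let $r_i$ be the scale of $V_i$ from Proposition \ref{P-scale}, and define $\Lambda$ by $m^{C_0}\Lambda^{-c_0/\Theta}=m^{-100}$. Then $\Lambda\geq m^{100}$ and $\Theta\leq\log\Lambda\leq C\Theta\log m$. For $j\leq0$ let $A_j$ be the product of the $V_i$ with $\Lambda^j\leq r_i<\Lambda^{j+1}$. We only consider the indices with $A_j\neq1$, of which there are at most $m^3$. Put
\[
B_j(x)=\{h\in A_j:d(x,hx)\leq\Lambda^{j-4}\},\qquad B(x)=\prod_jB_j(x)\subset A .
\]

\emph{Step 1. The set $B(x)$ is usually large.} Let $t_j=\Lambda^{2j-10}$ and $t_j'=\Lambda^{2j+8}$. The function $\ell_{A_j}$ is at most the sum of the $\ell_{V_i}$ with $V_i\subset A_j$. Hence
\[
\nu\{\ell_{A_j}>\lambda\Lambda^{j+3}\}\leq m^{-97}\lambda^{-c_0/\Theta}\qquad(\lambda\geq1).
\]
For $j\leq-5$, this and \eqref{E-moment} give
\[
\int\ell_{A_j}^2d\nu\leq\Lambda^{-4}+Cm^{-46},\qquad\int\log(1+\ell_{A_j}^2/t_j')\,d\nu\leq\Lambda^{-2}+C\Theta m^{-97}.
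\]
So $D_{A_j}(t_j')\leq m^{-10}$ by \eqref{E-Dpoint}, and \eqref{E-drop} gives
\[
D_{A_j}(t_j)\leq C\log\Lambda\,\big(k(t_j)-k(et_j')+m^{-9}\big).
\]
Each number lies in at most ten of the intervals $[t_j,et_j']$, so the differences $k(t_j)-k(et_j')$ sum to at most $30m$. For the indices $-4\leq j\leq0$, the bounds \eqref{E-Dpoint} and \eqref{E-moment} give $D_{A_j}(t_j)\leq Cm\log\Lambda$ directly. By Markov's inequality there is $K\leq Cm\log\Lambda$ such that
\[
\sum_jD_{A_j}(x,t_j)\leq K
\]
outside a set of $\nu$-measure $1/100$.

Fix such an $x$. Let $E$ be the ball of radius $\Lambda^{j-4}/2$ about $x$, and put $b_j=|B_j(x)|/|A_j|$ and $\theta=e^{m-\Lambda^2/64}$. By \eqref{E-tail}, the set $E$ has mass at least $1-\theta$ for $p_{t_j}(x,\cdot)$ and at most $b_j+\theta$ for $p_{t_j}^{A_j}(x,\cdot)$. Relative entropy does not increase on passing to the partition $\{E,M\setminus E\}$, so
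\[
D_{A_j}(x,t_j)\geq-\tfrac12\log(b_j+\theta)-m^{-3}.
\]
Since $\theta\leq m^{-3}e^{-2K-2}$, it follows that $b_j\geq(1-m^{-3})\exp(-2D_{A_j}(x,t_j)-2m^{-3})$. Multiplying over $j$ gives
\begin{equation}\label{E-large}
|B(x)|\geq e^{-2K-4}|A| .
\end{equation}

When \eqref{E-large} holds, let $\Sigma(x)$ be the set of characters of $A$ whose real part has mean at least $1/2$ on $B(x)$. Otherwise let $\Sigma(x)$ be empty. By Parseval's identity, $|\Sigma(x)|\leq4e^{2K+4}$. The assignment $x\mapsto\Sigma(x)$ is $G$-equivariant and $\nu$ is $G$-invariant. So for every character $\chi$,
\begin{equation}\label{E-rare}
\nu\{x:\chi\in\Sigma(x)\}\leq\frac{4e^{2K+4}}{|G\chi|}.
\end{equation}

\emph{Step 2. A random character with a large orbit.} Fix $z\in M$ and let $u_j=\Lambda^{2j-4}$. The function $h\mapsto\beta_{u_j}(z,hz)$ is positive definite on $A_j$, and equals $1$ at the identity. So there is a random character $\chi_z$ of $A$ with
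\[
\E\chi_z(h)=\prod_j\beta_{u_j}(z,h_jz)\qquad\text{for }h=(h_j)\in\prod_jA_j .
\]
Since $A$ is abelian, the law of $\chi_z$ depends only on the orbit $Az$. Suppose that
\begin{equation}\label{E-resolved}
\ell_{V_i}(z)\geq r_i/\Lambda\qquad\text{for all }i .
\end{equation}
The probability that $\chi_z$ is trivial on $V_i\subset A_j$ is the mean of $\beta_{u_j}(z,hz)$ over $V_i$. Half of the elements of $V_i$ move $z$ by at least $\Lambda^{j-1}/2$, so by \eqref{E-beta} this mean is at most $0.51$.

The abelian group $Q$ acts irreducibly on the dual of $V_i$. Thus an element of $G$ that fixes a nontrivial character of $V_i$ centralizes $V_i$. It follows that
\[
\log|G\chi|\geq\sum_{i:\ \chi|_{V_i}\neq1}\log[G_{i-1}:G_i].
\]
For $\chi=\chi_z$ the right side is at most $\log|Q|$, and its expectation is at least $0.49\log|Q|$. Hence $|G\chi_z|\geq|Q|^{1/4}$ with probability at least $0.32$.

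\emph{Step 3. Comparing two points.} Put $R_0=40\sqrt{m\Theta}\leq Cm$ and $\delta=m^{-12}$. For $y\in M$ let
\[
U_y=\tfrac\delta2\min\{d(\cdot,Ay),R_0\}^2 .
\]
By Laplacian comparison, $U_y$ satisfies the hypotheses of Proposition \ref{P-Lip}. Choose $x$ and $y$ independently with law $\nu$, put $z=\Phi_{U_y}(x)$, and then choose $\chi_z$. By Step 1 and Propositions \ref{P-weight}, \ref{P-scale} and \ref{P-Lip}, the following hold together with probability at least $0.96$:
\begin{itemize}
\item the points $x$ and $y$ lie within $R_0/4$ of $o$;
\item $x$ satisfies \eqref{E-large} and $z$ satisfies \eqref{E-resolved};
\item $d(z,hz)\leq\Lambda^{j-3}$ for all $j$ and all $h\in B_j(x)$.
\end{itemize}
In that case \eqref{E-beta} gives $\E(1-\operatorname{Re}\chi_z(h))\leq m^3\Lambda^{-2}$ for $h\in B(x)$. So $\chi_z\in\Sigma(x)$ with conditional probability at least $0.99$. Let $\Psi(x,z)$ be the probability that both $\chi_z\in\Sigma(x)$ and $|G\chi_z|\geq|Q|^{1/4}$. By Step 2,
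\begin{equation}\label{E-lower}
\iint_{d(o,x),\,d(o,y)\leq R_0/4}\Psi\big(x,\Phi_{U_y}(x)\big)\,d\nu(x)\,d\nu(y)\geq\frac14 .
\end{equation}

The function $\Psi$ descends to $M/A\times M/A$. For $x,y$ as in \eqref{E-lower}, the image of $z$ in $M/A$ lies on a minimal geodesic from $Ax$ to $Ay$, at the fraction $\delta/(1+\delta)$ of its length. Fix $x$. By the Bishop-Gromov inequality, in its measure contraction form on $M/A$, the map $Ay\mapsto Az$ pushes volume forward to at most $C(2/\delta)^m$ times volume. Also $w(y)\leq e^{R_0}w(z)$. So the left side of \eqref{E-lower} is at most
\[
Ce^{R_0}(2/\delta)^m\iint\Psi\,d\nu\,d\nu\leq Ce^{R_0}(2/\delta)^m\,e^{2K}|Q|^{-1/4},
\]
where we used \eqref{E-rare}. Hence $\log|Q|\leq Cm\log\Lambda$.
\end{proof}

The passage to arbitrary finite groups is group theory. A reduction of this kind for Jordan's theorem was given by Mundet i Riera-Turull \cite{MT}. Call $(L,A)$ a \emph{test pair} if $L$ is a finite group, $A$ is a product of abelian minimal normal subgroups of $L$, $C_L(A)=A$, and $L/A$ is abelian. Its \emph{index} is $[L:A]$.

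\begin{prop}\label{P-group}
Let $G$ be a finite group and $a\geq3$. Suppose that every test pair of the form $(L/N,A/N)$, with $F(G)\subset A\subset L\subset G$, has index at most $a$. Then $\log[G:F(G)]\leq C\log^2a$.
\end{prop}

\begin{proof}
We use two theorems on solvable groups, both found in \cite{MW}. Gasch\"utz's theorem says that for a finite solvable group $R$, the quotient of $F(R)$ by the Frattini subgroup of $R$ is a faithful completely reducible $R/F(R)$-module. The P\'alfy-Wolf theorem says that a solvable group with a faithful completely reducible finite module $V$ has order at most $|V|^{9/4}$.

Let $R$ be the solvable radical of $G$, so that $F(R)=F(G)$. Put $Y=F(R/F(G))$, and let $Q$ be a maximal abelian normal subgroup of $Y$. Since $Q$ is subnormal in $R/F(G)$, Clifford's theorem shows that Gasch\"utz's module is completely reducible for $Q$. This gives a test pair, so $|Q|\leq a$. As $Y$ is nilpotent, $C_Y(Q)=Q$, and hence $|Y|\leq|Q||\Aut Q|\leq a^{1+\log_2a}$. The two theorems, applied to $R/F(G)$, give $[R:F(G)]\leq|Y|^{13/4}$.

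The group $G/R$ embeds in the automorphism group of its socle $S_1\times\dots\times S_k$, where the $S_i$ are nonabelian simple. We claim that each $S_i$ has a section which is a test pair of some index $a_i\geq2$, with $\log|S_i|\leq C\log^2a_i$. We check this using the classification.
\begin{itemize}
\item A minimal non-nilpotent subgroup has a quotient which is a test pair of prime index. This covers any finite list of simple groups.
\item The alternating group of degree $d$ contains $A_4^{\lfloor d/4\rfloor}$, which gives the index $3^{\lfloor d/4\rfloor}$.
\item A group of Lie type of rank $l$ over $\mathbb F_q$ has order at most $q^{Cl^2}$. Unless it is a Suzuki group, it has a section $PSL_2(q)^s$ with $s\geq\max(1,cl)$; in classical groups this comes from block diagonal subgroups. Each factor supplies a test pair of index at least $\max\{2,(q-1)/2\}$, namely a Borel subgroup if $q\geq4$, and the whole factor if $q\leq3$. A Suzuki group contains $\mathbb F_q\rtimes\mathbb F_q^*$, of index $q-1$. So $a_i\geq q^{cl}$.
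\end{itemize}
The product of these sections is a test pair, so $\prod a_i\leq a$ and $k\leq\log_2a$. Finite simple groups are generated by two elements, and therefore
\[
\log[G:R]\leq\log k!+2\sum_i\log|S_i|\leq C\log^2a . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-finite}]
Take $m=\max(n,m_0)$. In case (a), if $c$ is small, we can rescale so that $\Ric\geq-m^{-3}$ and the given orbit has diameter at most $1$. In case (b) we rescale so that $\diam M\leq1$. Proposition \ref{P-core} applies to every section $L/N$ of $G$ acting on $M/N$, with $\Theta\leq Cm$ in case (a) and $\Theta=1$ in case (b). Proposition \ref{P-group} gives both bounds. The last assertion follows because a compact Lie group has a finite subgroup that meets every component \cite{BS}.
\end{proof}

A group generated by short loops may have long orbits. So for Theorem \ref{T-main} we must also treat the part of $A$ that acts beyond the scale of the curvature bound. There $Q$ turns out to act on a lattice. We write abelian groups additively, and $kB=B+\dots+B$.

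\begin{prop}\label{P-lattice}
Let a finite group $Q$ act on finite abelian groups $A_i$, $i\geq1$. Let $B_i\subset A_i$ be symmetric $Q$-invariant generating sets containing $0$, and suppose that $\limsup_i|kB_i|/|B_i|=O(k^n)$ as $k\to\infty$. Then, along a subsequence, there are an integer $k_0$ and $Q$-invariant subgroups $H_i\subset k_0B_i$ such that the image of $Q$ in $\Aut(A_i/H_i)$ has order at most $3^{n^2}$.
\end{prop}

\begin{proof}
We drop the index $i$, pass to subsequences freely, and say ``bounded'' for bounded independently of $i$. The ratio $|2B|/|B|$ is bounded. By the theorem of Green-Ruzsa \cite{GR}, the set $4B$ then contains a coset progression
\[
\Pi=H_0+\Big\{x_0+\sum_jv_jx_j:0\leq v_j\leq N_j\Big\},
\]
where $H_0$ is a subgroup, the $N_j$ are positive integers, and both the number of $x_j$ and $|B|/|\Pi|$ are bounded. A maximal family of disjoint translates $b+\Pi$ with $b\in B$ has bounded size, because these translates lie in $5B$. The sets $b+\Pi-\Pi$ cover $B$. Adjoin these elements $b$ to the $x_j$, with $N_j=1$. We obtain a surjection $\pi:\Z^d\to A/H_0$ with $d$ fixed, and a norm $\|v\|=\max_j|v_j|/N_j$ on $\R^d$. The image of the unit ball, pulled back to $A$, contains $B$ and lies in a bounded multiple of $B$.

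We may assume that each successive minimum of $\ker\pi$ is bounded or tends to infinity. Let $W\subset\R^d$ be spanned by vectors realizing the bounded ones. Every point of $W$ is within bounded distance of $W\cap\ker\pi$. Hence the preimage $H\subset A$ of $\pi(\Z^d\cap W)$ lies in $k_0B$ for some bounded $k_0$. Give the lattice $Z=\Z^d/(\Z^d\cap W)$ the quotient norm from $\R^d/W$. An element of $Z$ of norm at most $k$ has a representative in $\Z^d$ of norm at most $k+O(1)$. So the minimal norm of a nonzero element of $\ker(Z\to A/H)$ tends to infinity.

It follows that, for fixed $k$ and large $i$, each element of the image of $kB$ in $A/H$ has a unique lift to $Z$ of norm at most $k$, and that these lifts respect addition. Since $Z$ is torsion-free, the image of $k_0B$ contains no nontrivial subgroup. Therefore $H$ is $Q$-invariant.

For $g\in Q$ define $\tilde g:\Z^d\to Z$ by sending the $j$th basis vector to the lift of $gx_j$. Adding basis vectors one at a time, we see that $\tilde g(v)$ is the lift of $g(\pi(v)+H)$ whenever $\|v\|$ is bounded. In particular $\tilde g$ vanishes on the vectors spanning $W$, so it descends to $Z$. By uniqueness of lifts, $g\mapsto\tilde g$ is a representation $Q\to GL(Z)$ covering the action on $A/H$.

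Let $l$ be the rank of $Z$. Every point of $\R^d/W$ is within distance $1$ of $Z$. So the ball of radius $k$ contains at least a fixed multiple of $k^l$ points of $Z$ at mutual distances greater than $2$. For large $i$ they give disjoint translates of $B$ inside $O(k)B$. Hence $l\leq n$. By Minkowski's lemma a finite subgroup of $GL_l(\Z)$ embeds in $GL_l(\mathbb F_3)$, and the proposition follows.
\end{proof}

We use the theorem of Kapovitch-Wilking in the following form.

\begin{thm}[Kapovitch-Wilking {\cite[Theorem 1]{KW}}]\label{T-KW}
There are $\varepsilon_1(n)>0$ and $C_1(n)$ such that, on a complete $n$-manifold with $\Ric\geq-(n-1)$, the loops of length at most $\varepsilon_1$ at a point generate a subgroup of the fundamental group which has a normal nilpotent subgroup of index at most $C_1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T-main}]
Let $a_0=\exp(Cn^2\log n)$ be the bound for $|Q|$ in Proposition \ref{P-core}, with $m=\max(n,m_0)$. Let $\Gamma$ be generated by the loops of length at most $\varepsilon\leq\varepsilon_1$. We claim that, if $\varepsilon$ is small in terms of $n$, every finite quotient $G$ of $\Gamma$ satisfies the hypothesis of Proposition \ref{P-group} with $a=3^{n^2}a_0$.

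Otherwise there is a sequence of manifolds, with $\varepsilon\to0$, and test pairs $(L/N,A/N)$ of larger index. Since $F(G)\subset A$, Theorem \ref{T-KW} gives $[G:A]\leq C_1$. So we may assume that $Q=L/A$ is a fixed group. By Schreier's lemma, $A$ is generated by words of length at most $2C_1$ in the short loops, and each coset of $A$ contains such a word. Divide the universal cover by the preimage of $N$ in $\Gamma$, call the resulting manifold $X$, and write $L$ and $A$ for $L/N$ and $A/N$. Then $L$ acts freely on $X$. Rescale $X$ so that the length $2C_1\varepsilon$ becomes $1$. Its lower Ricci bound now tends to $0$.

Let $B$ be the union of the $L$-conjugates of $\{h\in A:d(o,ho)\leq1\}$. This set generates $A$, and its elements move $o$ by at most $3$. For fixed $k$ and small $\varepsilon$, the Bishop-Gromov inequality shows that $kB$ is covered by $O(k^n)$ translates of $B$. Let $H\subset k_0B$ be the subgroup given by Proposition \ref{P-lattice}. Since $A$ is completely reducible, $A=H\times A'$ with $A'$ normal in $L$. The group $L/A'$ acts on $X/A'$ with an orbit of diameter at most $3k_0+1$. After a fixed rescaling, Proposition \ref{P-core} applies to it for small $\varepsilon$. So the image of $Q$ in $\Aut H$ has order at most $a_0$. Its image in $\Aut A'\cong\Aut(A/H)$ has order at most $3^{n^2}$. Hence $|Q|\leq3^{n^2}a_0$, a contradiction.

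By Proposition \ref{P-group}, $[G:F(G)]\leq\exp(Cn^4\log^2n)$ for every finite quotient $G$ of $\Gamma$. Take a decreasing sequence of normal subgroups $N_i\subset\Gamma$ of finite index, cofinal among the subgroups of finite index. The preimages of the groups $F(\Gamma/N_i)$ decrease and have index at most $\exp(Cn^4\log^2n)$, so they stabilize at a normal subgroup $\Gamma_0$. This group is finitely generated and virtually nilpotent, and all its finite quotients are nilpotent. It is therefore polycyclic, and by Hirsch's theorem \cite{Hi} a polycyclic group with only nilpotent finite quotients is nilpotent.
\end{proof}

We do not expect the exponents to be optimal. Proposition \ref{P-group} squares the logarithm of the bound, and the weight costs a further factor $\Theta$ in Proposition \ref{P-core}. Theorem \ref{T-KW} is the only reason why we know that $\Gamma$ has enough finite quotients, and it is also used to keep the generators of subgroups short. This leaves the following problem.

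\begin{q}
Does Theorem \ref{T-main} hold with index at most $n^{Cn}$? Can one take $\varepsilon(n)=n^{-C}$, as for the orbit diameter in Theorem \ref{T-finite}?
\end{q}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Bi} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem{Bo} S. Bobkov, \emph{Isoperimetric and analytic inequalities for log-concave probability measures}, Ann. Probab. 27 (1999).

\bibitem{BS} A. Borel, J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).

\bibitem{BGT} E. Breuillard, B. Green, T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

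\bibitem{BK} P. Buser, H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem{CN} T. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem{DT} C. De Lellis, P. Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012).

\bibitem{DSZZ} Q. Deng, J. Santos-Rodr\'iguez, S. Zamora, X. Zhao, \emph{Margulis lemma on $\mathrm{RCD}(K,N)$ spaces}, preprint, 2023.

\bibitem{FY} K. Fukaya, T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

\bibitem{GKMS} F. Galaz-Garc\'ia, M. Kell, A. Mondino, G. Sosa, \emph{On quotients of spaces with Ricci curvature bounded below}, J. Funct. Anal. 275 (2018).

\bibitem{Gi} N. Gigli, \emph{On the regularity of harmonic maps from $\mathrm{RCD}(K,N)$ to $\mathrm{CAT}(0)$ spaces and related results}, Ars Inven. Anal. (2023).

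\bibitem{GR} B. Green, I. Ruzsa, \emph{Freiman's theorem in an arbitrary abelian group}, J. London Math. Soc. 75 (2007).

\bibitem{He} W. He, \emph{Isometry group of Sasaki-Einstein metric}, C. R. Math. Acad. Sci. Paris 352 (2014).

\bibitem{Hi} K. A. Hirsch, \emph{On infinite soluble groups III}, Proc. London Math. Soc. 49 (1946).

\bibitem{KPT} V. Kapovitch, A. Petrunin, W. Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010).

\bibitem{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{MW} O. Manz, T. Wolf, \emph{Representations of solvable groups}, Cambridge University Press, 1993.

\bibitem{MSY} D. Martelli, J. Sparks, S.-T. Yau, \emph{Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).

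\bibitem{MS} A. Mondino, D. Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.

\bibitem{MT} I. Mundet i Riera, A. Turull, \emph{Boosting an analogue of Jordan's theorem for finite groups}, Adv. Math. 272 (2015).

\bibitem{PS} Yu. Prokhorov, C. Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).

\bibitem{ZY} J. Q. Zhong, H. C. Yang, \emph{On the estimate of the first eigenvalue of a compact Riemannian manifold}, Sci. Sinica Ser. A 27 (1984).

\end{thebibliography}

\end{document}
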